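\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\title[Superexponential divisibility of cycle classes]{Superexponential divisibility of cycle classes\\ on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

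\begin{abstract}
On a very general principally polarized abelian variety of dimension $g$, a subvariety of codimension $k$ and dimension $d\geq 1$ has class $m\cdot[\Theta]^k/k!$. Engel and Schreieder proved that the primes up to $(k+1)/2$ divide $m$. We show that each of the $d$ dimensions contributes a factor of its own: $m$ is divisible by $a_1\cdots a_d$ whenever $\sum(2a_i-1)<g$, and by $p^e$ whenever $e\leq d$ and $ep\leq\min(k,g/2)$. For $k\geq g/2$ this gives $m\geq(cd)^{g/2}$ with an absolute constant $c>0$. The proof studies how correspondences act on tropical tori in families.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are complex unless another ground field is named. For a principally polarized abelian variety $(X,\Theta)$ of dimension $g$, put
$$
\theta_k=[\Theta]^k/k!\in H^{2k}(X,\Z).
$$
If $(X,\Theta)$ is very general, the algebraic classes of degree $2k$ are the multiples of $m_k(g)\cdot\theta_k$, for a positive divisor $m_k(g)$ of $k!$. Engel and Schreieder \cite[Theorem 1.1]{ES} proved that for $k<g$ every prime $p\leq(k+1)/2$ divides $m_k(g)$, so that $m_k(g)\geq e^{k/2+o(k)}$. Their bound detects each prime once and does not depend on the dimension of the cycle.

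We prove that the divisibility accumulates with the dimension.

\begin{theorem}\label{thm:main}
Let $Z$ be an algebraic cycle of codimension $k\geq1$ and dimension $d\geq1$ on a very general principally polarized abelian variety of dimension $g=k+d$, with $[Z]=m\cdot\theta_k$. Then:
\begin{enumerate}
\item $a_1a_2\cdots a_d\mid m$ for all positive integers $a_1,\dots,a_d$ with $\sum_{i}(2a_i-1)<g$;
\item $p^e\mid m$ for all primes $p$ and all $1\leq e\leq d$ with $ep\leq\min(k,g/2)$.
\end{enumerate}
\end{theorem}

The theorem of \cite{ES} is the case $(a_1,\dots,a_d)=(p,1,\dots,1)$ of (1). For $g=20$ and $k=16$, it gives the divisor $2\cdot3\cdot5\cdot7$, while Theorem \ref{thm:main} gives $2^5\cdot3^3\cdot5^2\cdot7$. In terms of Chebyshev's function $\vartheta(x)=\sum_{p\leq x}\log p$, we obtain the following.

\begin{corollary}\label{cor:growth}
Let $1\leq k<g$, $d=g-k$ and $n=\min(k,g/2)$. Then
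$$
\exp\bigl(\vartheta(n)+\vartheta(n/2)+\dots+\vartheta(n/d)\bigr)\ \big|\ m_k(g).
$$
There is an absolute constant $c>0$ such that $m_k(g)\geq\bigl(c\cdot\min(k,d)\bigr)^{n}$. In particular,
$$
m_k(g)\geq(cd)^{g/2}\qquad\text{for all } g/2\leq k<g.
$$
\end{corollary}

For fixed $d$, the prime number theorem turns the first statement into
$$
\log m_{g-d}(g)\geq\Bigl(1+\frac12+\dots+\frac1d+o(1)\Bigr)\frac g2 .
$$
As soon as $k$ and $d$ both tend to infinity, however slowly, the growth of $m_k(g)$ is superexponential in $k$. Outside a narrow range of small dimensions, we find the order of magnitude of $\log m_k(g)$.

\begin{corollary}\label{cor:factorial}
Fix $0<\epsilon\leq1$. As $k\to\infty$, we have, uniformly in $g\geq k+k^\epsilon$,
$$
(k!)^{\epsilon/2-o(1)}\leq m_k(g)\leq k!.
$$
If $k/g\to\alpha\in[\frac12,1)$, then $m_k(g)\geq(k!)^{1/(2\alpha)-o(1)}$.
\end{corollary}

We do not determine $m_k(g)$ exactly. Our method says nothing about primes $p>g/2$, and for bounded $d$ our lower bound is still exponential. The simplest guess, that $m_k(g)=k!$ for all $k<g$ once $g$ is large, is false; see Remark \ref{rem:upper}.

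The failure of the integral Hodge conjecture for abelian varieties is due to Engel, de Gaay Fortman and Schreieder. They showed that $m_k(g)$ is even for $g\geq4$ and $2\leq k<g$ \cite{EGFS}, and that $m_5(6)=6$ \cite{EGFS6}. These papers and \cite{ES} reduce the problem for curves to one about regular matroids, and pass from curves to other cycles by specialization. From them we take the idea of using degenerations with many parameters, as well as the specialization step. We do not use the reduction to matroids. Instead, we turn a $d$-cycle on $X$ into a correspondence from $X^d$ to $X$, and prove an integrality theorem for correspondences.

To state it, let $X_1,\dots,X_e$ be principally polarized abelian varieties, let $r_1,\dots,r_e\geq1$, and put
$$
X=X_1\times\dots\times X_e,\qquad Y=X_1^{r_1}\times\dots\times X_e^{r_e}.
$$
A tuple of integers $n=(n_{ji})$, where $1\leq j\leq e$ and $1\leq i\leq r_j$, defines a homomorphism
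$$
[n]\colon Y\to X,\qquad (x_{ji})\mapsto\Bigl(\sum_i n_{ji}x_{ji}\Bigr)_j .
$$
A cycle $\gamma$ on $Y\times X$ of dimension $\dim Y$ acts by $\gamma^*\alpha=\mathrm{pr}_{Y*}([\gamma]\cdot \mathrm{pr}_X^*\alpha)$. We call $\alpha\in H^*(X,\C)$ \emph{isotropic} if it lies in $\ext^*(V_1\oplus\dots\oplus V_e)$ for some Lagrangian subspaces $V_j\subset H^1(X_j,\C)$.

\begin{theorem}\label{thm:corr}
Let $(X_1,\dots,X_e)\in\mathcal A_{g_1}\times\dots\times\mathcal A_{g_e}$ be very general. Let $\gamma$ be a cycle with integer coefficients on $Y\times X$, of dimension $\dim Y$. Assume that $\gamma^*=\sum_nc_n[n]^*$ on isotropic classes, where the sum is finite and $c_n\in\Q$. Then
$$
\sum_nc_n\prod_{j,i}\binom{n_{ji}}{a_{ji}}\in\Z
$$
for all positive integers $a_{ji}$ such that $\sum_{i}(2a_{ji}-1)<g_j$ for every $j$.
\end{theorem}

The proof has two parts. In Section \ref{sec:algebra} we prove the same integrality for maps between chain complexes of tori that are compatible, in the derived sense, with sufficiently many quotient tori. In Section \ref{sec:geometry} we show that a correspondence gives such a map. That correspondences act on the topological cohomology of Berkovich spaces over a single valued field is known; see Vezzani \cite{Vez}. We need this action integrally and in families. The main difficulty is that $\gamma$ is defined only after a base change whose degree may be divisible by $p$. We remove this base change with Artin's vanishing theorem (Lemma \ref{lem:retraction}).

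\section{Integrality of operations via quotient lattices}\label{sec:algebra}

\subsection{Operations}
Fix a prime $p$, an integer $r\geq1$, and the lattice $L=\Z^g$. Let $\cP(L)$ be the countable set of torsion-free quotients of $L$. It is a category, with one arrow $M\to M'$ when $M'$ is a quotient of $M$. Subsets $\cP\subset\cP(L)$ are always assumed to contain $L$. We write $D(\cP)$ for the derived category of functors from $\cP$ to $\Z_p$-modules, and $\Lambda^b$ for the functor $M\mapsto\ext^bM\otimes\Z_p$.

Let $C(M)$ be the reduced normalized bar complex of the group $M$. It lives in homological degrees $b\geq1$, and $C_b(M)$ is the quotient of $\Z_p[M^b]$ by the tuples with a zero entry. Thus $C_b(M)$ is functorially a direct summand of $\Z_p[M^b]$. We have $H_b(C)=\Lambda^b$ for $b\geq1$, where $v_1\wedge\dots\wedge v_b$ is the class of the cycle
\begin{equation}\label{eq:cycle}
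\sum_{\tau\in S_b}\operatorname{sgn}(\tau)\,[v_{\tau(1)},\dots,v_{\tau(b)}].
\end{equation}
For $b\in\Z^r_{\geq1}$, we put $\Lambda^b=\Lambda^{b_1}\otimes\dots\otimes\Lambda^{b_r}$. The homology of $C^{\otimes r}$ is the sum of these functors. We use the usual multi-index notation $|b|$, $b!$, $x^b$ and $\binom xb$.

\begin{definition}
An \emph{operation} on $\cP$ is a morphism $\eta\colon C^{\otimes r}\to C$ in $D(\cP)$.
\end{definition}

For $n\in\Z^r$, the shuffle map and the homomorphism $M^r\to M$, $(x_i)\mapsto\sum n_ix_i$, give an operation $[n]$. It acts on $\Lambda^b$ as $n^b$ times the wedge product.

Let $|b|\leq g$. Cutting the standard vectors $\varepsilon_1,\dots,\varepsilon_{|b|}$ into consecutive blocks of lengths $b_1,\dots,b_r$ gives an element of $\Lambda^b(L)$. Let $\lambda_b(\eta)\in\Z_p$ be the coefficient of $\varepsilon_1\wedge\dots\wedge \varepsilon_{|b|}$ in its image under $\eta$. For $a\in\Z^r_{\geq1}$ with $|a|\leq g$, write $\binom xa=\sum_bs_{a,b}x^b$. Only exponents with $1\leq b_i\leq a_i$ occur, and we define
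$$
\Phi_a(\eta)\coloneqq\sum_bs_{a,b}\lambda_b(\eta)\in\Q_p .
$$
Then $\Phi_a([n])=\binom na$. The goal of this section is the following.

\begin{theorem}\label{thm:algebra}
Let $a\in\Z^r_{\geq1}$ satisfy $2|a|<g+r$. There is a finite subset $\cP\subset\cP(L)$ such that $\Phi_a(\eta)\in\Z_p$ for all operations $\eta$ on $\cP$.
\end{theorem}

\subsection{Two acyclicity lemmas}
The first lemma is a variant of the known acyclicity of exterior powers on Tits buildings; compare Lusztig \cite{Lus} and Dupont \cite[Chapter 3]{Dup}.

\begin{lemma}\label{lem:acyclic}
Let $N$ be a free $\Z_p$-module of rank $h$, generated by a countable family $(v_i)_{i\in I}$. For finite $J\subset I$, let $N_J$ be the largest torsion-free quotient of $N/\langle v_i:i\in J\rangle$. Then the alternating \v Cech complex
$$
K(N,I)\colon\quad \ext^bN\to\prod_{|J|=1}\ext^bN_J\to\prod_{|J|=2}\ext^bN_J\to\cdots,
$$
starting in degree $0$, has no cohomology in degrees less than $h-b$.
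\end{lemma}

\begin{proof}
We may assume $b<h$. For finite $I$, we use induction on $|I|$. Since $\Z_p$ is local, some subfamily is a basis. If this is the whole family, the complex is the sum, over all $I_0\subset I$ of cardinality $b$, of the augmented cochain complexes of the simplices on $I\setminus I_0$. Hence it is exact.

Otherwise, pick $i$ outside the basis. Separating the sets $J$ that contain $i$ gives an exact sequence
$$
0\to K(N_{\{i\}},I\setminus\{i\})[-1]\to K(N,I)\to K(N,I\setminus\{i\})\to0 .
$$
As $N_{\{i\}}$ has rank at least $h-1$, the claim follows by induction.

For infinite $I$, the complex is the limit of a tower of surjections between the complexes of finite generating subfamilies, and the Milnor sequence concludes the proof.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $s\geq0$ and $0\leq b<g$, and consider the functor $G_s(M)=\Z_p[M^s]$ on $\cP(L)$. Then
$$
\Ext^i(G_s,\Lambda^b)=0\qquad\text{for }0<i<g-b .
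$$
Every morphism $G_s\to\Lambda^b$ has the form
\begin{equation}\label{eq:natural}
[v_1,\dots,v_s]\mapsto\sum_{J\subset\{1,\dots,s\}}\omega_J\wedge\bigwedge_{j\in J}v_j,\qquad\omega_J\in\Lambda^{b-|J|}(L).
\end{equation}
\end{lemma}

\begin{proof}
For $M_0\in\cP(L)$, let $P_{M_0}$ be the functor with value $\Z_p$ on the quotients of $M_0$ and value $0$ elsewhere. We have $\Hom(P_{M_0},G)=G(M_0)$, so $P_{M_0}$ is projective.

Let $\Delta=(\Delta_1,\dots,\Delta_s)$ be a tuple of non-empty finite subsets of $L$, and put $\deg\Delta=\sum(|\Delta_j|-1)$. Let $L_\Delta$ be the largest torsion-free quotient of $L$ in which each $\Delta_j$ becomes a point. Its rank is at least $g-\deg\Delta$. The functors $\bigoplus_{\deg\Delta=i}P_{L_\Delta}$ form a projective resolution of $G_s$. Indeed, for $s=1$ its value at $M$ is the chain complex of the disjoint union of the simplices spanned by the fibers of $L\to M$, and the general case is a tensor power of this one. So the Ext groups are the cohomology groups of
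$$
E_s(b)\coloneqq\prod_{\Delta}\Lambda^b(L_\Delta).
$$

Sending the $j$-th basis vector $u_j$ of $\Z^s$ to the image of $\Delta_j$ defines maps $L\oplus\Z^s\to L_\Delta$, and hence an augmentation $\Lambda^b(L\oplus\Z^s)\to E_s(b)$. Both assertions follow if its cone has no cohomology in degrees less than $g-b$. We prove this by induction on $s$, the case $s=0$ being trivial.

Fix $\Delta'=(\Delta_1,\dots,\Delta_{s-1})$ of degree $i$, and let $N=(L_{\Delta'}\oplus\Z u_s)\otimes\Z_p$. This module has rank at least $g-i+1$ and is generated by the vectors $u_s-x$ with $x\in L$. In the notation of Lemma \ref{lem:acyclic}, we have $N_{\Delta_s}=L_\Delta\otimes\Z_p$. By that lemma, the cone of
$$
\ext^bN\to\prod_{\Delta_s}\Lambda^b(L_\Delta)
$$
has no cohomology in degrees less than $g-i-b$. Now $\ext^bN=\Lambda^b(L_{\Delta'})\oplus\Lambda^{b-1}(L_{\Delta'})$. Filtering by $i$, we see that the cone of $E_{s-1}(b)\oplus E_{s-1}(b-1)\to E_s(b)$ has no cohomology in degrees less than $g-b$. This completes the induction.
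\end{proof}

\subsection{Proof of Theorem \ref{thm:algebra}}
We first treat operations on all of $\cP(L)$.

\begin{lemma}\label{lem:leading}
Let $h\geq1$ with $2h<g+r$, and let $\xi\colon C^{\otimes r}\to\Lambda^h[h]$ be a morphism in $D(\cP(L))$. For each $b$ with $|b|=h$, it acts on $\Lambda^b$ as $b!\,\omega_b$ times the wedge product, for some $\omega_b\in\Z_p$. If all $\omega_b$ vanish, then $\xi=0$.
\end{lemma}

\begin{proof}
The complex $C^{\otimes r}$ starts in degree $r$, so we may assume $h\geq r$, and then $h<g$. Its term of degree $s$ is a finite sum of direct summands of $G_s$. For $r\leq s<h$ we have $0<h-s\leq h-r<g-h$, so Lemma \ref{lem:ext} gives $\Ext^{h-s}(G_s,\Lambda^h)=0$. By the hyperext spectral sequence, $\xi$ is represented by a map of complexes.

Such a map consists of natural maps $C_{b_1}\otimes\dots\otimes C_{b_r}\to\Lambda^h$ for $|b|=h$. Each of them is a map \eqref{eq:natural} in $h$ variables which vanishes whenever one variable is zero. It is therefore equal to $\omega_b\cdot v_1\wedge\dots\wedge v_h$ with $\omega_b\in\Z_p$. Evaluation on tensor products of the cycles \eqref{eq:cycle} produces the factor $b!$.
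\end{proof}

\begin{lemma}\label{lem:standard}
Let $2h<g+r$. Every operation on $\cP(L)$ acts on homology in degrees at most $h$ like a $\Z_p$-linear combination of the operations $[n]$.
\end{lemma}

\begin{proof}
Let $C\to\tau_{\leq h}C$ be the truncation that keeps the homology in degrees at most $h$. There are triangles $\Lambda^h[h]\to\tau_{\leq h}C\to\tau_{\leq h-1}C$. By induction on $h$ and the last assertion of Lemma \ref{lem:leading}, an operation that is zero on homology in degrees at most $h$ induces the zero morphism to $\tau_{\leq h}C$.

We now prove the lemma by induction on $h$. We may assume that the given operation $\eta$ is zero on homology in degrees less than $h$. Then the induced morphism to $\tau_{\leq h}C$ lifts to $\Lambda^h[h]$. Let $\omega_b$ be the resulting constants from Lemma \ref{lem:leading}. For $|b|=h$, consider the finite difference
$$
D_b\coloneqq\sum_{0\leq n\leq b}(-1)^{|b|-|n|}\binom bn[n].
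$$
It acts on $\Lambda^b$ as $b!$ times the wedge product, and it kills $\Lambda^{b'}$ if $b'_i<b_i$ for some $i$. So $\eta$ and $\sum_b\omega_bD_b$ agree on homology in degrees at most $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Since $\Phi_a([n])\in\Z$, Lemma \ref{lem:standard} shows that $\Phi_a$ is integral on all operations on $\cP(L)$.

Exhaust $\cP(L)$ by finite subsets $\cP_1\subset\cP_2\subset\cdots$. For any $\cP$, the complex $R\Hom_{\cP}(C^{\otimes r},C)$ is the total complex of the products of $\Hom(C^{\otimes r}(M_0),C(M_i))$ over the strict chains $M_0\to\dots\to M_i$ in $\cP$. This has two consequences. First, the module $O_j$ of operations on $\cP_j$ is finitely generated over $\Z_p$, hence compact. Second, by the Milnor sequence, every element of $\varprojlim O_j$ comes from an operation on $\cP(L)$.

The subsets $\{\eta\in O_j:\Phi_a(\eta)\notin\Z_p\}$ are therefore compact and have empty inverse limit. So one of them is empty.
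\end{proof}

\section{Construction of operations from correspondences}\label{sec:geometry}

This section proves the following.

\begin{theorem}\label{thm:geometry}
In the situation of Theorem \ref{thm:corr}, let $L_j=\Z^{g_j}$ and let $\cP_j\subset\cP(L_j)$ be finite subsets. Then there is a morphism
$$
\eta\colon C^{\otimes r_1}\boxtimes\dots\boxtimes C^{\otimes r_e}\to C\boxtimes\dots\boxtimes C
$$
in $D(\cP_1\times\dots\times\cP_e)$ whose value at $(L_1,\dots,L_e)$ acts on homology as $\sum_nc_n[n]$.
\end{theorem}

\subsection{Tropicalization in families}\label{subsec:trop}
Let $L$ be a lattice. Let $(Q_s)_{s\in S}$ be a finite family of positive semidefinite integral symmetric bilinear forms on $L$ whose sum is positive definite. Put $\sigma=\R_{\geq0}^S$, with interior $\sigma^\circ$, and $Q_t=\sum t_sQ_s$ for $t\in\sigma$. For $F\subset S$, let
$$
L_F=L\Big/\bigcap_{s\in F}\ker Q_s,\qquad \T_F=L_F\otimes\R/\Z,\qquad\T=\T_S .
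$$
The function
$$
\varphi_t(y)\coloneqq\min_{l\in L}Q_t(y+l,y+l)
$$
is continuous on $\sigma\times\T$. Indeed, it is upper semicontinuous as an infimum. It is lower semicontinuous because each $\varphi_t$ is continuous and $\varphi_{t'}\geq(1-\epsilon)\varphi_t$ for $t'$ near $t$.

If $t$ has support $F$, then $\varphi_t$ vanishes precisely on the kernel of $\T\to\T_F$. Let $T$ be the quotient of $\sigma\times\T$ that identifies $(t,y)$ and $(t,y')$ when $\varphi_t(y-y')=0$. Then $T$ is Hausdorff, the projection $\pi\colon T\to\sigma$ is proper, and its fiber over a point with support $F$ is $\T_F$.

Let $R=\C\{q_s:s\in S\}$ be the ring of convergent power series and $K$ its fraction field. Put $q(l,l')=\prod_sq_s^{Q_s(l,l')}$. The theta series
$$
f_{n,\mu}(z)=\sum_{l\in L}q(l,2\mu+nl)\,z^{\mu+nl},\qquad n\geq1,
$$
where $\mu$ runs through representatives of $L/nL$, form a basis of the degree $n$ part of a graded $K$-algebra. Its Proj is a principally polarized abelian variety $X_K$ with theta divisor $\Theta=\{f_{1,0}=0\}$. This is Mumford's degeneration \cite{Mum}, with period matrix $\frac1{\pi i}\sum_s\log(q_s)Q_s$.

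Let $E$ be a field containing $K$. By a valuation on $E$ we mean a real valuation $v$ that is non-negative on $R$. It defines a point $t=(v(q_s))_s\in\sigma$, and we call $v$ \emph{interior} if $t\in\sigma^\circ$. Over the completion at an interior valuation, there is a uniformization
$$
X^{\an}=\Hom(L,\mathbb G_m)^{\an}/L,\qquad\text{where $l\in L$ acts through }q(2l,\cdot).
$$
The map $\trop\colon X^{\an}\to\T$ sends $z$ to the point $y$ with $v(z^l)=2Q_t(y,l)$ for all $l$. It has a section, the skeleton, which sends $y$ to the Gauss valuation
$$
v_y\Bigl(\sum_l c_lz^l\Bigr)=\min_l\bigl(v(c_l)+2Q_t(y,l)\bigr).
$$
Completing the square gives, for $c_\mu\in E$,
\begin{equation}\label{eq:gauss}
v_y\Bigl(\sum_\mu c_\mu f_{n,\mu}\Bigr)+nQ_t(y,y)=\min_\mu\Bigl(v(c_\mu)+n\varphi_t\bigl(y+\tfrac\mu n\bigr)-\tfrac1nQ_t(\mu,\mu)\Bigr).
\end{equation}

\begin{definition}
A \emph{family of valuations} on $E$ is a locally compact Hausdorff space $A$ together with valuations $v_a$ on $E$, for $a\in A$, such that $a\mapsto v_a(c)$ is continuous for all $c\in E^*$ and $v_a$ is interior for a dense set of $a$.
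\end{definition}

A family comes with a continuous map $A\to\sigma$.

\begin{lemma}\label{lem:families}
Let $A$ be a family of valuations on $E$.
\begin{enumerate}
\item The Gauss valuations $v_{a,y}$ extend to a family $A\times_\sigma T$ of valuations on the function field $E(X)$.
\item For $P\in X(E)$, the points $\trop(P)$ at the interior valuations extend to a continuous map $A\to T$ over $\sigma$.
\item For a finite extension $E'/E$, the pairs $(a,w)$ with $w$ an extension of $v_a$ form a family $A'$ of valuations on $E'$. The map $\kappa\colon A'\to A$ is proper with finite fibers. Summation over the fibers, weighted by the local degrees, defines a trace $\kappa_*\Z\to\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A rational function is a quotient of two theta series of the same degree $n$. The right hand side of \eqref{eq:gauss} is continuous on $A\times_\sigma T$. The points over $\sigma^\circ$ are dense in this space, and a limit of valuations is a valuation.

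(2) By the theorem of the square, there is a function $f\in E(X)$ with divisor $2(\Theta+P)+(\Theta-2P)-3\Theta$. Let $v_a$ be interior, let $\tilde P$ be a lift of $P$ to the torus, and put $y=\trop(P)$. Then $f$ is a constant multiple of $f_{1,0}(z/\tilde P)^2f_{1,0}(z\tilde P^2)/f_{1,0}(z)^3$. By \eqref{eq:gauss},
$$
v_{a,x}(f)+3\varphi_t(x)=2\varphi_t(x-y)+\varphi_t(x+2y)+\text{const}
$$
as functions of $x\in\T$. Let $\mathcal C$ be the Banach space of continuous functions on $\T$ modulo constants. By (1), the left hand side defines a continuous map $A\to\sigma\times\mathcal C$. The right hand side defines a continuous map $\Psi\colon T\to\sigma\times\mathcal C$. By density of the interior valuations, it suffices to show that $\Psi$ is a closed embedding. As $T$ is proper over $\sigma$, we only have to check injectivity.

The Fourier coefficient of the right hand side at a character $\chi\neq1$ of $\T$ is $\hat\varphi_t(\chi)\bigl(2\chi(y)^{-1}+\chi(y)^2\bigr)$. The function $u\mapsto2/u+u^2$ is injective on the unit circle, since two distinct points with the same image would satisfy $uu'(u+u')=2$. So $\Psi(t,y)=\Psi(t,y')$ implies $\chi(y)=\chi(y')$ whenever $\hat\varphi_t(\chi)\neq0$. Then $\varphi_t$ is invariant under translation by $y-y'$, and so $\varphi_t(y-y')=\varphi_t(0)=0$.

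(3) We topologize $A'$ as a closed subset of $A\times\R^{E'^*}$. Let $c\in E'^*$. The numbers $w(c)$, for $w$ extending $v_a$ and counted with the local degrees, are read off from the Newton polygon of the characteristic polynomial of $c$. This multiset therefore varies continuously with $a$. In particular each coordinate is locally bounded over $A$, so $\kappa$ is proper by Tychonoff's theorem.

Given $a$, the approximation theorem provides an element $c$ on which the extensions of $v_a$ take distinct values. Over a neighborhood of $a$, the value at $c$ divides $A'$ into open and closed pieces, one through each point of $\kappa^{-1}(a)$. On each piece, the sum of the local degrees over a fiber is constant. Together with properness, this shows that the trace is well defined and that $\kappa$ is open. In particular, the interior valuations are dense in $A'$.
\end{proof}

\subsection{Removing the base change}
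A transfer argument would cost a factor $[K':K]$ in the next lemma. The use of perverse sheaves to avoid it is inspired by Bhatt's theorem that the constant sheaf on an absolute integral closure is perverse \cite{Bha}.

\begin{lemma}\label{lem:retraction}
For every finite extension $K'/K$ there is a family $\Sigma$ of valuations on $K'$ such that $\rho\colon\Sigma\to\sigma$ is proper and $\Z_\sigma\to R\rho_*\Z$ has a retraction.
\end{lemma}

\begin{proof}
Let $n=|S|$. Choose a projective morphism $\beta\colon B'\to\operatorname{Spec}R$, with $B'$ regular with function field $K'$, such that the zero locus of $\prod q_s$ is a simple normal crossing divisor $\sum_{i\in I}D_i$. After further blow-ups, every intersection of the $D_i$ is irreducible or empty. Let $\Sigma'\subset\R_{\geq0}^I$ be the union of the faces that correspond to non-empty intersections. Its points are monomial valuations on $K'$, and these depend continuously on the weights \cite[\S\S3--4]{JM}. The map to $\sigma$ is given by $\rho(x)_s=\sum_i\operatorname{ord}_{D_i}(q_s)x_i$, which is proper. We put $\Sigma^\circ=\rho^{-1}(\sigma^\circ)$ and let $\Sigma$ be its closure.

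Let $\xi$ generate $H^n_c(\sigma^\circ,\Z)$. We claim that $\rho^*\xi$ has order $N$ in $H^n_c(\Sigma^\circ,\Z/N)$ for every $N\geq1$.

\smallskip
\textbf{Step 1.} The claim implies the lemma.

The group $H^n_c(\Sigma^\circ,\Z)$ is finitely generated. By the claim, $\rho^*\xi$ is primitive modulo torsion, so it pairs to $1$ with some Borel--Moore class. The sheaf $\Z_\sigma$ is the derived pushforward of $\Z_{\sigma^\circ}$. Verdier duality on the manifold $\sigma^\circ$ therefore gives
$$
\Hom(R\rho_*\Z,\Z_\sigma)=H_n^{BM}(\Sigma^\circ,\Z),
$$
and our class corresponds to a retraction.

\smallskip
\textbf{Step 2.} We compare $\Sigma^\circ$ with a complex space.

Spread $\beta$ out to a proper analytic map over a neighborhood of a small closed polydisc. Let
$$
\bar U=\{0<|q_s|\leq\epsilon\text{ for all }s\},\qquad U=\{0<|q_s|<\epsilon\text{ for all }s\},
$$
and let $\bar U'$ and $U'$ be their preimages. Define $\Log\colon\bar U\to\sigma$ by $\Log(q)_s=\log(\epsilon/|q_s|)$. Since $U\cong\sigma^\circ\times(S^1)^n$, the class $\Log^*\xi$ generates $H^n_c(U,\Z/N)\cong\Z/N$.

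Choose continuous metrics on the line bundles $\mathcal O(D_i)$, and let $h_i$ be minus the logarithm of the norm of the canonical section. On $\bar U'$, the functions $h_i$ are bounded below, and the functions $\log|q_s|+\sum_i\operatorname{ord}_{D_i}(q_s)h_i$ are bounded. For a large constant $c$, we get a proper map
$$
\Log'=\bigl(\max(0,h_i-c)\bigr)_{i\in I}\colon\bar U'\to\Sigma'.
$$
The maps $\rho\circ\Log'$ and $\Log\circ\beta$ are at bounded distance from each other, and both have vanishing $s$-th coordinate where $|q_s|=\epsilon$. So the linear homotopy between them is a proper homotopy of maps of pairs $(\bar U',\bar U'\setminus U')\to(\sigma,\partial\sigma)$. Hence $\rho^*\xi$ pulls back to $\beta^*\Log^*\xi\in H^n_c(U',\Z/N)$.

\smallskip
\textbf{Step 3.} It remains to show that $\beta^*\colon H^n_c(U,\Z/N)\to H^n_c(U',\Z/N)$ is injective.

Choose a hypersurface $H\subset U$ outside of which $\beta$ is a finite covering, and let $f\colon U'\setminus\beta^{-1}(H)\to U$ be the restriction of $\beta$. Consider the composition
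$$
\Z/N[n]\to R\beta_*\Z/N[n]\to Rf_*\Z/N[n].
$$
The two outer terms are perverse sheaves on $U$. The composition is injective as a map of perverse sheaves, because it is injective outside $H$ and $\Z/N[n]$ has no non-zero subobject supported on $H$. Its cone $\mathcal F$ is thus perverse.

By Artin's vanishing theorem in its Stein form \cite[Theorem 10.3.8]{KS}, a perverse sheaf on a Stein manifold has no compactly supported cohomology in negative degrees. So $H^{-1}_c(U,\mathcal F)=0$, and the composition is injective on $H^0_c$. Hence so is its first arrow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geometry}}
We proceed in four steps.

\smallskip
\textbf{Step 1.} We choose the degeneration.

Let $L=\bigoplus L_j$ and $S=\bigsqcup\cP_j$. For $s=M\in\cP_j$, let $Q_s$ be the pullback under $L\to L_j\to M$ of a positive definite integral form on $M$. Enlarging the $\cP_j$ by quotients of rank one, we may assume that the $Q_s$ span $\bigoplus_j\operatorname{Sym}^2L_j^\vee\otimes\Q$.

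The variety $X_K$ of \S\ref{subsec:trop} is then a product of $e$ factors, and its period map to $\prod\mathcal A_{g_j}$ has open image. So its moduli point lies over the generic point of $\prod\mathcal A_{g_j,\Q}$. The same holds for the very general tuple $(X_1,\dots,X_e)$. Both $\C$ and $\bar K$ have the cardinality of the continuum, so there is a field isomorphism $\C\cong\bar K$ that identifies the two tuples. Let $K'/K$ be a finite extension over which all components of $\gamma$ are defined.

The variety $Y_K$ also arises from \S\ref{subsec:trop}, applied to the lattice $\bigoplus L_j^{r_j}$. We use the subscripts $X$ and $Y$ to distinguish the associated objects.

\smallskip
\textbf{Step 2.} We tropicalize $\gamma$.

Take $\Sigma$ from Lemma \ref{lem:retraction}. By Lemma \ref{lem:families}(1), $\Sigma\times_\sigma T_Y$ is a family of valuations on $K'(Y)$. Let $W$ be a component of $\gamma$ that dominates $Y$. Then $K'(W)$ is finite over $K'(Y)$, and the projection $W\to X$ is a point of $X(K'(W))$. Parts (3) and (2) of Lemma \ref{lem:families} give continuous maps
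$$
\Sigma\times_\sigma T_Y\xleftarrow{\ \kappa\ }A_W\longrightarrow\Sigma\times_\sigma T_X
$$
over $\Sigma$. We pull back along the second map, take the trace along $\kappa$, and sum over all such $W$ with their multiplicities in $\gamma$. By proper base change, the result is a morphism
$$
\psi\colon\rho^*R\pi_{X*}\Z\to\rho^*R\pi_{Y*}\Z .
$$

\smallskip
\textbf{Step 3.} At an interior $v\in\Sigma$, the map $\psi_v\colon H^*(\T_X,\Z)\to H^*(\T_Y,\Z)$ equals $\sum c_n[n]^*$.

We work with Berkovich spaces over a completed algebraic closure of $(K',v)$ containing $\bar K$. Their topological cohomology maps to the $\ell$-adic \'etale cohomology of the varieties \cite{Ber2}. We view the latter inside complex cohomology by means of an embedding $\Q_\ell\subset\C$.

The torsion points of the uniformizing torus are maximal isotropic for the Weil pairing. Hence $\trop^*$ identifies $H^*(\T_X,\C)$ with $\ext^*(\bigoplus V_j)$ for certain Lagrangians $V_j\subset H^1(X_j,\C)$. It identifies $H^*(\T_Y,\C)$ with $\ext^*(\bigoplus V_j^{r_j})$, and it commutes with the maps $[n]^*$.

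Choose a dense open $Y^\circ\subset Y$ over which the dominant components of $\gamma$ are finite \'etale and the others are empty. Berkovich's deformation retraction of $Y^{\an}$ onto the skeleton \cite[\S\S6.3, 6.5]{Ber} immediately moves every point to one above the generic point of $Y$. So it preserves $Y^{\circ,\an}$, and the topological cohomology of $Y^{\circ,\an}$ is that of $\T_Y$.

For a finite \'etale cover of $Y^{\circ,\an}$, the topological trace weighted by local degrees is compatible with the \'etale trace, since both are sums over geometric preimages. On the skeleton, the topological trace is the one used in Step 2. It follows that, for $\alpha\in H^b(\T_X,\Z)$, the classes $\psi_v\alpha$ and $\gamma^*\alpha$ have the same image in $H^b(Y^\circ,\C)$. As $\alpha$ is isotropic,
$$
\psi_v\alpha-\sum c_n[n]^*\alpha\ \in\ \mathcal N\cap\ext^b\Bigl(\bigoplus V_j^{r_j}\Bigr),\qquad
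\mathcal N\coloneqq\ker\bigl(H^b(Y,\C)\to H^b(Y^\circ,\C)\bigr).
$$

The space $\mathcal N$ is the complexification of a sub-Hodge structure without $(b,0)$-part. It is therefore stable under the Hodge group, which is $\prod\mathrm{Sp}_{2g_j}$ because our tuple is very general. Some complex point of this group carries each $V_j$ to $H^{1,0}(X_j)$, and hence carries $\ext^b(\bigoplus V_j^{r_j})$ to $H^{b,0}(Y)$. So the above intersection is zero.

\smallskip
\textbf{Step 4.} We descend to $\sigma$.

By adjunction, the projection formula and Lemma \ref{lem:retraction}, $\psi$ gives a morphism
$$
\bar\psi\colon R\pi_{X*}\Z\to R\pi_{Y*}\Z\otimes^LR\rho_*\Z\to R\pi_{Y*}\Z .
$$
At $t\in\sigma^\circ$, the first arrow induces $H^*(\T_X)\to H^*(\T_Y)\otimes H^*(\rho^{-1}(t))$. By Step 3, its component in $H^*(\T_Y)\otimes H^0(\rho^{-1}(t))$ is $\sum c_n[n]^*\otimes1$. The retraction sends $1$ to $1$ and kills the higher cohomology of $\rho^{-1}(t)$. So $\bar\psi_t$ acts as $\sum c_n[n]^*$.

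For $F\subset S$, consider the open set $\sigma_F=\{t\in\sigma:t_s>0\text{ for all }s\in F\}$. For both $X$ and $Y$, the natural map $\pi^{-1}(\sigma_F)\to\T_F$ is a homotopy equivalence, as one sees by shrinking the coordinates outside $F$ to zero. These maps are compatible with inclusions of subsets $F$. We apply $R\Gamma(\sigma_F,-)$ to $\bar\psi$ for all $F$ at once, and dualize. This gives a morphism of chain complexes
$$
C_*(\T_{Y,F},\Z_p)\to C_*(\T_{X,F},\Z_p)
$$
in the derived category of diagrams indexed by $F$.

To $(M_j)\in\prod\cP_j$ we assign the set $F\subset S$ which consists, for each $j$, of the quotients of $M_j$ in $\cP_j$. This assignment is monotone, and the tori $\T_{X,F}$ and $\T_{Y,F}$ are functorial classifying spaces of $\bigoplus M_j$ and $\bigoplus M_j^{r_j}$. We restrict the diagram accordingly, apply the Eilenberg--Zilber theorem, and pass to the direct summands that are reduced in every factor. The result is the required morphism $\eta$. \qed

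\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Fix a prime $p$ and write $a_j=(a_{ji})_i$. The hypothesis says that $2|a_j|<g_j+r_j$. Choose $\cP_j$ for $a_j$ as in Theorem \ref{thm:algebra}, and then $\eta$ as in Theorem \ref{thm:geometry}.

Since $\cP_j$ is a finite poset and $C$ has bounded, finitely generated homology, $C$ and $C^{\otimes r_j}$ are perfect objects of $D(\cP_j)$. So $K_j=R\Hom_{\cP_j}(C^{\otimes r_j},C)$ is a perfect complex of $\Z_p$-modules, and
$$
\eta\in H^0(K_1\otimes^L\dots\otimes^LK_e).
$$
By the K\"unneth formula, $\eta$ is, up to torsion, a sum of products $\eta_1\boxtimes\dots\boxtimes\eta_e$ with $\eta_j\in H^{i_j}(K_j)$.

The tensor product $\Phi$ of the $\Phi_{a_j}$ is a rational linear combination of matrix coefficients of the action on homology, and these coefficients preserve the degree in each factor. Thus $\Phi$ kills torsion, as well as all products with some $i_j\neq0$. On the remaining products it takes the value $\prod_j\Phi_{a_j}(\eta_j)\in\Z_p$. Hence
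$$
\sum_nc_n\prod_{j,i}\binom{n_{ji}}{a_{ji}}=\Phi(\eta)\in\Z_p .
$$
As $p$ was arbitrary, this rational number is an integer.
\end{proof}

We will use the following special case. Let $\mathbf 1=(1,\dots,1)$. For $\alpha\in H^*(X,\C)$, let $\delta(\alpha)$ be the K\"unneth component of $[\mathbf 1]^*\alpha$ that has degree one in each of the $\sum r_j$ factors of $Y$.

\begin{corollary}\label{cor:log}
Let $X$, $Y$ and $a_{ji}$ be as in Theorem \ref{thm:corr}. If a cycle $\gamma$ on $Y\times X$ satisfies $\gamma^*=m\delta$ on isotropic classes, with $m\in\Z$, then $\prod_{j,i}a_{ji}$ divides $m$.
\end{corollary}

\begin{proof}
The K\"unneth component of $[n]^*\alpha$ of multidegree $b$ is $n^b$ times that of $[\mathbf1]^*\alpha$. By interpolation, there are finitely many $c_n\in\Q$ such that $\sum c_nn^b$ is $m$ for $b=\mathbf 1$, and is zero for all other $b$ with entries between $0$ and $2\dim X$. Then $m\delta=\sum c_n[n]^*$. The coefficient of $x$ in the polynomial $\binom xa$ is $(-1)^{a-1}/a$. So the integer in Theorem \ref{thm:corr} equals $\pm m/\prod a_{ji}$.
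\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a Lagrangian $V\subset H^1(X,\C)$, choose a basis $x_1,\dots,x_g,y_1,\dots,y_g$ of $H^1(X,\C)$ with $x_u\in V$ and $[\Theta]=\sum x_uy_u$. The Poincar\'e divisor $\wp$ on $X\times X$ has class $\sum(x_u'y_u+x_uy_u')$, where primes refer to the first factor.

\smallskip
\textbf{Step 1.} We prove (1).

Let $Y=X^d$. Let $\wp_i$ be the pullback of $\wp$ to $Y\times X$ from the product of the $i$-th factor of $Y$ with $X$. Consider
$$
\gamma=\mathrm{pr}_X^*Z\cdot\wp_1\cdots\wp_d,
$$
a cycle of codimension $g$. Let $\alpha=x_1\cdots x_b$. For degree reasons, $\gamma^*\alpha=0$ unless $b=d$. For $b=d$, a term survives integration over $X$ only if the $\wp_i$ supply $y_1,\dots,y_d$ in some order and $\theta_k$ supplies $\prod_{u>d}x_uy_u$. Therefore
$$
\gamma^*\alpha=\pm m\sum_{\tau\in S_d}\operatorname{sgn}(\tau)\,x_{\tau(1)}\otimes\dots\otimes x_{\tau(d)}=\pm m\,\delta(\alpha),
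$$
with a sign depending only on $d$. Corollary \ref{cor:log}, with $e=1$ and $r_1=d$, gives (1).

\smallskip
\textbf{Step 2.} We prove (2) when $g=2ep$ and $e\leq d\leq ep$.

Specialize $X$ to a very general product $X_1\times\dots\times X_e$ with $\dim X_j=2p$. The class $m\theta_k$ stays algebraic, and we still write $Z$ for a cycle that represents it. Write $d=\sum d_j$ with $1\leq d_j\leq p$. Let $\wp_j$ now denote the pullback to $X\times X$ of the Poincar\'e divisor of $X_j$, and consider
$$
\gamma=\mathrm{pr}_2^*\Bigl(Z\cdot\prod_j\Theta_j^{d_j-1}\Bigr)\cdot\wp_1\cdots\wp_e .
$$
The class $\theta_k$ is the sum of the products $\prod_j[\Theta_j]^{k_j}/k_j!$ with $\sum k_j=k$. Let $\alpha=\alpha_1\cdots\alpha_e$ with $\alpha_j\in\ext^{b_j}V_j$. Counting the $x$'s and $y$'s on $X_j$, we see that a term of $\gamma^*\alpha$ vanishes unless $b_j=1$ and $k_j=2p-d_j$ for all $j$. Hence
$$
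\gamma^*=\pm m\prod_j\frac{(2p-1)!}{(2p-d_j)!}\cdot\delta
$$
on isotropic classes. The product is prime to $p$ because $d_j\leq p$. Corollary \ref{cor:log}, with $r_j=1$ and $a_{j1}=p$, gives $p^e\mid m$.

\smallskip
\textbf{Step 3.} We prove (2) in general.

As in \cite[Section 4]{ES}, we may specialize $X$ to a product with an elliptic curve, and then push forward or restrict to the other factor. This lowers either $k$ or $d$ by one and does not change $m$. So it suffices to find $k'\leq k$ and $d'\leq d$ to which Step 2 applies. Take
$$
d'=\max(e,2ep-k),\qquad k'=2ep-d'\leq k .
$$
We have $d'\leq d$ because $e\leq d$ and $2ep\leq g$. We have $e\leq d'\leq ep$ because $ep\leq k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The exponent of $p$ in $\exp\sum_{e\leq d}\vartheta(n/e)$ is $\min(d,\lfloor n/p\rfloor)$. So the divisibility is a restatement of Theorem \ref{thm:main}(2).

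Let $h=\min(k,d)$, so that $1\leq h\leq n$. For $n/h<p\leq n$, the above exponent is $\lfloor n/p\rfloor$. The estimates $\sum_{p\leq x}(\log p)/p=\log x+O(1)$ of Mertens and $\vartheta(x)=O(x)$ of Chebyshev now give
$$
\log m_k(g)\geq\sum_{n/h<p\leq n}\Bigl(\frac np-1\Bigr)\log p\geq n\log h-O(n),
$$
with an absolute implied constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factorial}]
We use Corollary \ref{cor:growth} and $\log k!\sim k\log k$. In the first case, $n\geq k/2$ and $\min(k,d)\geq k^\epsilon$. In the second, $n\sim k/(2\alpha)$ and $\log\min(k,d)\sim\log k$.
\end{proof}

\begin{remark}\label{rem:upper}
If $p^{d+1}\mid k$ for some prime $p$, then $m_k(k+d)<k!$. To see this, put $g=k+d$ and choose an isogeny $f\colon(X',\Theta')\to(X,\Theta)$ of degree $p^g$ with $f^*[\Theta]=p[\Theta']$. The vector bundle $\mathcal E=f_*\mathcal O(\Theta')$ pulls back to a sum of $p^g$ translates of $\mathcal O(\Theta')$. Hence
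$$
c_k(\mathcal E)=\binom{p^g}{k}\frac{k!}{p^k}\cdot\theta_k .
$$
The coefficient has $p$-adic valuation $v_p(k!)+d-v_p(k)$, which is less than $v_p(k!)$.
\end{remark}

\end{document}
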